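\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cur}{\mathbf{i}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\allowdisplaybreaks

\title{Separation of the distance, resistance and cut time \\ exponents of the random walk trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the first $n$ steps of simple random walk in three dimensions, we show that the number of cut times, the effective resistance between the endpoints of the trace, and the graph distance between these endpoints are separated from one another by positive powers of $n$. In two dimensions, we obtain the same separation between cut times and resistance.
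\end{abstract}

\section{Introduction}

Run a simple random walk $S$ on $\Z^d$ from the origin, and let $\G_{0,n}$ be the graph formed by the sites and edges used in its first $n$ steps. Three quantities measure how far $S(n)$ is from the origin in this graph: the graph distance $D_n$, the effective resistance $R_n$, and the number $\C_n$ of cut times. They satisfy
\begin{equation}\label{weak}
\C_n-1\le R_n\le D_n .
\end{equation}

When $d\ge4$, these inequalities lose only a constant factor on average. All three expectations are linear in $n$ for $d\ge5$ (see \cite{BL,Cr}), and of order $n(\log n)^{-1/2}$ for $d=4$. The latter is due to Lawler \cite{La92} for cut times, and to Shiraishi and Watanabe \cite{SW}, sharpening \cite{Sh12}, for $R_n$ and $D_n$.

For $d=2,3$, only cut times are well understood. Lawler \cite{LaCut} proved that $E(\C_n)\asymp n^{1-\zeta_d}$, where $\zeta_2=5/8$ by \cite{LSW}, and $0<\zeta_3\le1/2$. Burdzy and Lawler \cite{BL} conjectured that $E(R_n)$ and $E(D_n)$ also follow power laws. As recalled in \cite{SW}, the two exponents are expected to differ. For a Brownian analogue of the trace, whose vertices are unit time intervals, Shiraishi \cite{Sh26} recently proved that the distance exponent exists when $d=3$. B\"aumler and Hutchcroft \cite{BH} proved that both exponents exist when $d=2,3$.

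The comparisons between the three exponents in these works are the weak ones corresponding to \eqref{weak}, and any gaps must be small. For $d=3$, simulations give about $0.71$ for cut times \cite{BLP} and $0.74$ for the distance \cite{SLD}. For $d=2$, the simulated resistance exponent in \cite{BH} is close to that of cut times, and it is asked there whether the two are equal.

Our main result is that in three dimensions both inequalities in \eqref{weak} lose a power of $n$.

\begin{theorem}\label{main}
Let $d=3$. There exist $\delta>0$ and $C<\infty$ such that, for all $n\ge1$,
\begin{equation}\label{main1}
E(\C_n)\le Cn^{-\delta}E(R_n)\qquad\text{and}\qquad E(R_n)\le Cn^{-\delta}E(D_n).
\end{equation}
Moreover, almost surely, $\C_n\le n^{-\delta}R_n\le n^{-2\delta}D_n$ for all large $n$.
\end{theorem}

We also answer the random walk form of the question from \cite{BH}.

\begin{theorem}\label{plane}
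Let $d=2$. There exist $c,\delta>0$ such that $E(R_n)\ge cn^{3/8+\delta}$ for all $n\ge1$. In particular, the first inequality in \eqref{main1} holds for $d=2$.
\end{theorem}

These statements hold for every $n$, so they do not presuppose the existence of the exponents, which we do not address. The upper exponents are strictly ordered, and so are the lower ones. We do not prove the second inequality in \eqref{main1} for $d=2$.

Both halves of Theorem \ref{main} come from one fact about electrical currents: edges with a large current dissipate a negligible part of the energy. This is a form of the multifractality of currents predicted for random fractal networks in \cite{ARC}.

\begin{theorem}\label{current}
Let $d=3$ and $\sigma,A>0$. There exists $\delta>0$ such that, for all large $n$, the following holds with probability at least $1-n^{-A}$. For all vertices $x,y$ of $\G_{0,n}$ with $|x-y|\ge n^\sigma$, the unit current $\cur$ from $x$ to $y$ in $\G_{0,n}$ satisfies
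\begin{equation}\label{current1}
\sum_{e\,:\,|\cur(e)|\ge n^{-\delta}}\cur(e)^2\le n^{-3\delta}R_{\G_{0,n}}(x,y),
\end{equation}
and consequently $R_{\G_{0,n}}(x,y)\le 2n^{-\delta}d_{\G_{0,n}}(x,y)$.
\end{theorem}

Let us outline the proof of Theorem \ref{current}. A \emph{splitter} is a piece of the trace which is attached to the rest by two edges and contains three parallel wires of comparable resistance. A splitter divides the current, so an edge inside $k$ nested splitters carries a current exponentially small in $k$. Splitters have positive probability at many scales. The difficulty is that currents and geodesics choose their routes after seeing the whole trace, and might avoid the splitters altogether.

Proposition \ref{block} excludes this: with high probability, \emph{every} long path in the trace passes through a splitter of comparable size. We first show that deleting a polynomially sparse, independent set of balls breaks the trace into small pieces. For this, we place the walk inside a cluster of the Gaussian free field by Lupu's isomorphism \cite{Lu}, and exchange the deleted balls for a shift of the level. A local resampling then replaces the deleted balls by splitters. It follows that splitters take a fixed share of the local energy at a positive fraction of the scales around every point, and a porosity argument gives \eqref{current1}.

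Several of the tools have precedents. The exchange of defects for a shift is in the spirit of \cite{AG,DGRSY}. The estimate on the capacity of a cluster goes back to \cite{LW,DW,DPR}. Lemma \ref{porous} is a variant of the mean porosity arguments of \cite{KR,BS}. Interval maxima and record scales, as in Section \ref{sec:res}, are used for Brownian distances in \cite{Sh26}; see also \cite{BH}.

Section \ref{sec:not} fixes notation and collects estimates on resistances and on events occurring at many scales. Section \ref{sec:paths} proves Proposition \ref{block}. Theorems \ref{main} and \ref{current} are proved in Section \ref{sec:main}. Section \ref{sec:plane} proves Theorem \ref{plane} by a separate argument.

\section{Notation and estimates}\label{sec:not}

\subsection{Notation}

We write $B(x,r)$ for the closed Euclidean ball, and omit integer parts when they are harmless. Constants $c,C$ may change from line to line. A \emph{scale} is a power of $L:=128$.

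For a time interval $I=[a,b]$, let $S(I)=S[a,b]=\{S(j):a\le j\le b\}$. Let $\G_I=\G_{a,b}$ be the graph on $S(I)$ with edges $\{S(j),S(j+1)\}$, $a\le j<b$, and put $\G=\G_{0,\infty}$. Each edge has unit resistance, however often it is crossed. Paths \emph{in the trace} are always self-avoiding. The graph distance and the effective resistance of a graph $F$ are denoted by $d_F$ and $R_F$.

A time $k\in[0,n]$ is a cut time up to $n$ if $S[0,k]\cap S[k+1,n]=\emptyset$. By \cite{LaCut}, for $d=2,3$,
\begin{equation}\label{cut}
P(k\text{ is a cut time up to }n)\le C\big(1+k\wedge(n-k)\big)^{-\zeta_d},\qquad P(\C_n\ge cn^{1-\zeta_d})\ge c.
\end{equation}

We use standard facts on electrical networks from \cite{LP}, in particular the following two. Under any unit current between two vertices, the voltage difference between $a$ and $b$ is at most $R_F(a,b)$. The unit current $\cur$ from $x$ to $y$ is the mean of a random path $\Gamma$ from $x$ to $y$, along which the voltage decreases, so that $|\cur(e)|$ is the probability that $e\in\Gamma$.

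We also use \emph{steering}. By the invariance principle, the walk follows a given polygonal curve of size $\rho$ within distance $\theta\rho$, in a prescribed time of order $\rho^2$, with probability bounded below for large $\rho$. The bound is uniform over compact families of curves. By the local central limit theorem, requiring in addition that the walk end at a given site of the right parity near the end of the curve costs a factor of order $\rho^{-d}$.

Until Section \ref{sec:plane}, we take $d=3$. Let $G$ be the Green's function and let $\capa(A)$ be the effective conductance from $A$ to infinity. If $\nu$ is a measure on $A$, then $\capa(A)\ge c\,\nu(A)^2/\sum_{x,y}\nu(x)\nu(y)G(x-y)$. Since $\sup_xE\sum_{t\le m}G(S(t)-x)\le C\sqrt m$, Kac's moment formula gives
\begin{equation}\label{kac}
\Big\|\sum_{s,t\le m}G\big(S(s)-S(t)\big)\Big\|_p\le C_pm^{3/2}\qquad(p\ge1).
\end{equation}

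\subsection{Resistance of a time interval}\label{sec:res}

For a time interval $I$, set
$$\Lambda(I)=\max_{[s,t]\subset I}R_{\G_{s,t}}\big(S(s),S(t)\big).$$
This is increasing in $I$ and subadditive under concatenation, and it bounds the resistance diameter of $\G_{I'}$ for all $I'\subset I$. For a scale $\rho$, let
$$g(\rho)=E\Lambda[0,\rho^2],\qquad h(\rho)=\max\big\{(\rho/\rho')^{1/2}g(\rho'):\rho'\le\rho\text{ is a scale}\big\}.$$
Then
\begin{equation}\label{hreg}
L^{1/2}h(\rho)\le h(L\rho)\le L^2h(\rho).
\end{equation}
For other $\rho\ge1$, we let $h(\rho)$ be the value of $h$ at the next scale. A scale is \emph{regular} if $h(\rho)=g(\rho)$.

\begin{lemma}\label{reg}
\begin{itemize}
\item[(i)] At least $k/3-C$ of the scales up to $L^k$ are regular.
\item[(ii)] For $p\ge1$ and $\rho\ge1$, we have $\|\Lambda[0,\rho^2]\|_p\le C_ph(\rho)$.
\item[(iii)] There exist $c,\iota>0$ such that every large regular $\rho$ admits $m\in[c\rho^2,\rho^2]$ with
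$$P\Big(R_{\G_{0,m}}\big(S[0,\iota m],S[(1-\iota)m,m]\big)\ge ch(\rho)\Big)\ge c.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sequence $h(L^k)L^{-k/2}$ increases only at regular scales, each time by a factor of at most $L^{3/2}$. By \eqref{weak}, \eqref{cut} and $\zeta_3\le1/2$, it is at least $cL^{k/2}$.

(ii) We may take $p\ge8$ and $\rho$ a scale. Put $x(\rho)=\|\Lambda[0,\rho^2]\|_p$. Subadditivity and Rosenthal's inequality give
$$x(L^a\rho)\le C_p\big(L^{2a}h(\rho)+L^{2a/p}x(\rho)\big).$$
Choose $a$ with $C_pL^{2a/p}\le L^{a/2}/2$. By \eqref{hreg}, $x(L^a\rho)/h(L^a\rho)\le C_pL^{2a}+x(\rho)/(2h(\rho))$. Hence $x/h$ is bounded.

(iii) Divide $[0,\rho^2]$ into $Q=L^{2a}$ equal intervals. By (ii) with $p=8$ and \eqref{hreg}, the largest of their $\Lambda$-values has mean at most $CQ^{-1/8}h(\rho)$. Fix $a$ so that this is at most $h(\rho)/4$. Now $\Lambda[0,\rho^2]$ is at most twice that largest value, plus the sum of $R_{\G_{s,t}}(S(s),S(t))$ over division points $s<t$. As $\rho$ is regular, some multiple $m$ of $\rho^2/Q$ has $E(R_m)\ge h(\rho)/(2Q^2)$. By (ii) and the Paley--Zygmund inequality, $P(R_m\ge3ch(\rho))\ge2c$ for some $c>0$.

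Take the optimal unit flow between $S[0,\iota m]$ and $S[(1-\iota)m,m]$, and join it to $S(0)$ and $S(m)$ inside these two sets. This shows that $R_m$ is at most the resistance between the sets plus $\Lambda[0,\iota m]+\Lambda[(1-\iota)m,m]$. The same bound is clear if the sets meet. The last two terms have mean at most $C\iota^{1/4}h(\rho)$, so it suffices to take $\iota$ small.
\end{proof}

\subsection{Estimates over many scales}

Fix $z\in\Z^3$. A \emph{piece} is a time interval $[\sigma,\tau]$, where $\sigma$ is a stopping time and $\tau$ is the first later time with $|S(\tau)-S(\sigma)|\ge|S(\sigma)-z|/4$. Its \emph{radius} is $|S(\sigma)-z|$.

\begin{lemma}\label{pieces}
There exist $c,C,\rho_*$, and for each $p\ge1$ a constant $T_p$, with the following property. Let $[\sigma_l,\tau_l]$ be a possibly finite sequence of pieces with $\tau_l\le\sigma_{l+1}$ and radii $r_l\in[a,b]$, where $a\ge\rho_*$. Put
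$$X_l=1+p\log^+\frac{\Lambda[\sigma_l,\tau_l]}{T_ph(r_l)}.$$
Then $P(\sum_lX_l\ge t)\le C(b/a)^{1/2}e^{-ct}$ for all $t$.
\end{lemma}

\begin{proof}
The function $f=G(\cdot-z)^{1/2}$ is superharmonic. For a piece $[0,\tau]$ started at $x$ with $|x-z|\ge\rho_*$, the ratio $G(S(\tau)-z)/G(x-z)$ has mean one, is at most $4$, and has variance bounded below. So $E^xf(S(\tau))\le(1-2c)f(x)$ for some $c>0$.

Since $\tau/|x-z|^2$ has exponential tails, Lemma \ref{reg}(ii) and subadditivity bound all moments of $\Lambda[0,\tau]/h(|x-z|)$. Taking $T_p$ large therefore gives
$$E^x\big[e^{cX_1}f(S(\tau))\big]\le e^c(1-c)f(x)\le f(x).$$
Thus $f(S(\tau_l))\exp(c\sum_{j\le l}X_j)\mathbf 1\{\sigma_l<\infty\}$ is a supermartingale, of mean at most $Ca^{-1/2}$. Since $f(S(\tau_l))\ge cb^{-1/2}$, the maximal inequality finishes the proof.
\end{proof}

Now cut the whole walk into pieces, starting each new piece at the first available time at which $|S-z|>\rho_*$. Let $Y(z,\rho)$ be the sum of $\Lambda$ over the pieces of radius at most $3\rho/2$. For large $\rho$, these pieces lie in $B(z,2\rho)$. They contain every step with an endpoint in $B(z,\rho)$, except steps which start in $B(z,\rho_*)$.

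\begin{corollary}\label{Y}
For all $A,\alpha>0$ there exists $T$ such that, for all $z$ and all large $k$,
$$P\big(Y(z,L^j)>Th(L^j)\text{ for more than }\alpha k\text{ values of }j\le k\big)\le e^{-Ak}.$$
\end{corollary}

\begin{proof}
Let $u_j$ be the sum of $X_l$ over the pieces with $\frac32L^{j-1}<r_l\le\frac32L^j$. By Lemma \ref{pieces}, $\sum_{j\le k}u_j\le M_0k$ with probability at least $1-e^{-Ak}$, where $M_0$ does not depend on $p$. Put $M=1+2M_0/\alpha$ and take $p=M$. By the one-sided Hardy--Littlewood inequality, all but $\alpha k$ values of $j\le k$ satisfy $u_j+\dots+u_{j-i}\le M(i+1)$ for every $i\ge0$.

For such $j$, at most $M(i+1)$ pieces contribute to $u_{j-i}$. By \eqref{hreg}, each of them has $\Lambda\le T_pe^{i+1}L^{2-i/2}h(L^j)$. Since $e<L^{1/2}$, the sum over $i$ converges.
\end{proof}

We next consider events that depend on the walk in a shell. Let $z\in2\Z^3$, let $\rho$ be a scale, and let $m$ be a positive even integer. Put
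$$U=U(z,\rho)=\{x:\rho\le|x-z|\le4\rho\}.$$
Consider infinite trajectories that start outside $U$ and eventually leave it for good. A \emph{visit} is a maximal time interval spent in $U$. We say that $\omega'$ \emph{extends} $\omega$ if the visits of $\omega$ can be shifted in time, each by a multiple of $m$, onto distinct visits of $\omega'$ so that
\begin{itemize}
\item $\omega'$ takes the same values as $\omega$ on corresponding visits, and
\item two times at distance $t$ are sent to times at distance at least $t\wedge\rho^2$.
\end{itemize}
A property is \emph{hereditary} if it passes from $\omega$ to all its extensions.

\begin{lemma}\label{local}
For every $A\ge1$ there exists $\eta\in(0,1)$ such that the following holds when $k$ and $\rho_1$ are large. Let $\rho_1<\dots<\rho_k$ be scales with $\rho_k/\rho_1\le e^{Ak}$. Let $\mathcal B_j$ be hereditary for $(z,\rho_j,m_j)$, where $m_j\le\eta\rho_j^2$. Suppose that a walk started at $z$ has $\mathcal B_j$ with probability at most $\eta$, for each $j$. Then $S$ has at least $k/2$ of the properties $\mathcal B_j$ with probability at most $e^{-Ak}$.
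\end{lemma}

Here $\mathcal B_j$ may be defined arbitrarily for $S$ at the one scale, if any, with $0\in U(z,\rho_j)$.

\begin{proof}
Let $U'=\{\rho/2\le|x-z|\le8\rho\}$ and $U''=\{\rho/4<|x-z|<16\rho\}$. The sets $U''$ at different scales are disjoint. We discard the scale, if any, with $0\in U''$. An \emph{excursion} runs from an entrance into $U'$ to the next exit from $U''$.

Each excursion begins with a piece. By Lemma \ref{pieces}, there is $M=M(A)$ such that the total number of excursions at the $k$ scales is at most $Mk/8$, except with probability $e^{-2Ak}$. In that case, the event in the lemma provides $k/4$ scales at which $\mathcal B_j$ holds and there are at most $M$ excursions. It suffices to bound the probability of this by $\eta_1^{k/4}$ for each fixed set of $k/4$ scales, with $\eta_1$ as small as we wish.

Fix a small $\theta\ge\eta$. For an excursion starting at time $\sigma$, let $\sigma'$ be the first multiple of $m$ after $\sigma+\theta\rho^2$. Call the excursion \emph{irregular} if it enters $U$ by time $\sigma'$ or lasts longer than $\rho^2/\theta$. Given the past at $\sigma$, this has probability at most $\epsilon(\theta)$, where $\epsilon(\theta)\to0$ as $\theta\to0$. If the excursion visits $U$ and is not irregular, its \emph{record} is its trajectory from time $\sigma'$ on. Given the past at $\sigma$, the record equals a specified trajectory $\omega$ of length $|\omega|$ with probability at most $C_\theta\rho^{-3}6^{-|\omega|}$.

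Call $(\omega_1,\dots,\omega_l)$, $l\le M$, \emph{bad} if it is the list of records of a trajectory which has $\mathcal B_j$ and no irregular excursion. Fix multiples $t_1<t_2<\cdots$ of $m$ such that $t_1$ and all gaps lie in $[3\rho^2/\theta,4\rho^2/\theta]$. By the local central limit theorem, a walk from $z$ follows $\omega_i$ from time $t_i$, for every $i\le l$, with probability at least $\prod_ic_\theta\rho^{-3}6^{-|\omega_i|}$. The parities match because $z\in2\Z^3$ and $m$ is even. For fixed $l$ these events are disjoint, and for a bad list they imply $\mathcal B_j$, by heredity. Hence
$$\sum_{\text{bad lists}}\ \prod_iC_\theta\rho^{-3}6^{-|\omega_i|}\le C(\theta,M)\,\eta.$$

At each of the $k/4$ scales, either one of the first $M$ excursions is irregular, or the records of some of them form a bad list. Specify one such outcome at each scale. Distinct excursions do not overlap in time. By the strong Markov property, applied in their order of occurrence, the probability of all the specified outcomes is at most the product of the bounds above. Summing over the outcomes, we may take $\eta_1=M\epsilon(\theta)+2^MC(\theta,M)\eta$. Choose $\theta$ small, and then $\eta$ small.
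\end{proof}

\section{Paths in the three-dimensional trace}\label{sec:paths}

\subsection{Splitters}

A time interval $I=[s,t]$, $s\ge1$, is \emph{isolated} if no point of $S(I)$ is visited at a time outside $I$. Then $\G_I$ is attached to the rest of the trace only by its \emph{terminal edges} $\{S(s-1),S(s)\}$ and $\{S(t),S(t+1)\}$. We call $S(s)$ and $S(t)$ its \emph{ends}. A path \emph{passes through} $I$ if it enters $\G_I$ by one terminal edge and then leaves by the other.

Fix $\varepsilon\in(0,1/100)$ and a scale $\rho$. The \emph{core} of an isolated interval $W$ is the set of points of $S(W)$ at distance at least $\varepsilon\rho$ from all points visited at times outside $W$. An isolated interval $H$ is an \emph{$(\varepsilon,\rho)$-splitter} if it is the union of consecutive nonempty intervals $P_0,W_1,P_1,W_2,P_2,W_3,P_3$ with the following properties.
\begin{itemize}
\item[(S1)] The \emph{wires} $W_1,W_2,W_3$ are isolated. The set $S(P_0)$ meets $S(P_2)$, the set $S(P_1)$ meets $S(P_3)$, and $S(P_0\cup P_2)\cap S(P_1\cup P_3)=\emptyset$.
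\item[(S2)] We have $\diam S(H)\le\rho/100$ and $\Lambda(H)\le h(\rho)/\varepsilon$.
\item[(S3)] For each wire $W$, every unit flow in $\G_W$ between its ends has energy at least $\varepsilon h(\rho)$ on the edges with both endpoints in the core of $W$.
\end{itemize}
Thus $\G_H$ consists of two connected parts joined by three wires. A path through $H$ passes through one of the wires, and by (S3) it visits the core of that wire.

\begin{lemma}\label{plant}
Let $\theta,\nu\in(0,1/100)$. There exist $a\in\mathbb N$ and $\varepsilon\in(0,\theta/4)$ such that the following holds for all large scales $\rho$ with $L^{-a}\rho$ regular. Suppose that $m=\nu\rho^2$ is an even integer, that $\theta\rho\le|x-y|\le\rho$, and that $x,y$ have the same parity. Consider an $m$-step walk from $x$ conditioned to end at $y$. With probability at least $\varepsilon$, this trajectory has an $(\varepsilon,\rho)$-splitter $H$ such that
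\begin{itemize}
\item $S(H)$ lies within $\theta\rho/4$ of the midpoint of the segment $[x,y]$;
\item the parts before and after $H$ are disjoint, and lie within $\theta\rho/4$ of the first and second halves of $[x,y]$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho'=L^{-a}\rho$. We use three kinds of short stretches of walk.

A \emph{cut stretch} has duration $m'=\rho'^2$ and a cut time in $(\iota m',(1-\iota)m')$. By \eqref{cut}, this has probability bounded below if $\iota$ is small. A \emph{resistor stretch} has the duration $m'$ and the property given by Lemma \ref{reg}(iii) at scale $\rho'$. We may use the same $\iota$ for both.

For either kind, let $\ell_-$ be the half-line from the initial point in direction $-e_1$, and let $\ell_+$ be the half-line from the final point in direction $e_1$. We also require that the stretch have diameter at most $C\rho'$, and that
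$$\dist(\ell_-,S[\iota m',m']),\qquad\dist(\ell_+,S[0,(1-\iota)m']),\qquad\dist(\ell_-,\ell_+)$$
be at least $4\theta_1\rho'$. Lines are polar for three-dimensional Brownian motion. So, for $C$ large and $\theta_1$ small, these requirements leave the probabilities bounded below.

A \emph{junction} is a pair of stretches, of duration $O(\rho'^2)$ and diameter $O(\rho')$, which start within $\rho'$ of a common point and intersect. By \eqref{kac}, the first has capacity at least $c\rho'$ with probability bounded below. Given this, the second hits it with probability bounded below, wherever it starts.

Choose a polygonal curve from $x$ to $y$ which coincides with $[x,y]$ at distance more than $\theta\rho/8$ from the midpoint. We require that it have exactly two double points $u,v$, met in the order $u,v,u,v$. Mark eleven \emph{stations} in the interior of sides with direction $e_1$. One is before the first passage at $u$, one is after the last passage at $v$, and there are three on each of the three arcs between $u$ and $v$. We arrange that the whole curve between the first and last stations is within $\theta\rho/8$ of the midpoint.

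Surround the stations, $u$ and $v$ by disjoint balls of radius $s=c(\theta)\rho\le\theta\rho/100$, in which the curve is a single chord or two crossing chords. By compactness, these choices can be made uniformly in $x,y$. Fix $a$ so large that the short stretches are much smaller than $s$, and their total duration is less than $m/2$.

Steer the walk along the curve within distance $\theta_1\rho'$, with the following interruptions. At $u$ and $v$, perform junctions and rejoin the curve inside the corresponding ball. At the middle station of each arc, perform a resistor stretch. At the other eight stations, perform cut stretches. After a stretch at a station, follow its half-line $\ell_+$ for a distance $s/2$, and then rejoin the curve inside the ball. The walk arriving at the station then meets the stretch only in its first $\iota$-fraction. The departing walk meets it only in its last $\iota$-fraction, and the arriving and departing walks are disjoint.

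Up to the last station, all this has probability at least some $c_1>0$. By Lemma \ref{reg}(ii), we may also require $\Lambda\le h(\rho)/\varepsilon$ for this part, if $\varepsilon$ is small. Steering the remaining part to end at $y$ at time $m$ has probability at least $c\rho^{-3}$, while $P^x(S(m)=y)\le C\rho^{-3}$. So the construction has conditional probability bounded below.

Let $H$ be the interval between the first and last of the eight cut edges. Let the wires be the intervals between the two cut edges on each arc. Then (S1) and (S2) hold. For small $\varepsilon$, each resistor stretch lies in the core of its wire. A unit flow through the wire induces a unit flow in the resistor stretch between its first and last $\iota$-fractions. Its energy there is at least $ch(\rho')\ge cL^{-2a}h(\rho)$, which gives (S3).
\end{proof}

\subsection{Deleting sparse balls}

In the rest of this section, $N$ is a scale, $K=L^{200\kappa}$ with $\kappa\in\mathbb N$, and $r=N/K$.

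\begin{proposition}\label{sparse}
Let $\Pi$ be independent of $S$ and contain each point of $\Z^3$ independently with probability $K^{-1/4}r^{-3}$. For each fixed $T\in\mathbb N$,
$$\lim_{K\to\infty}\limsup_{N\to\infty}P\big(\G_{0,TN^2}\text{ has a path }\gamma\text{ with }\diam\gamma\ge N/2,\ \dist(\gamma,\Pi)>11r\big)=0.$$
\end{proposition}

\begin{proof}
Put $n=TN^2$. It suffices to work on the event $\diam S[0,n]\le T'N$, with $T'$ fixed but arbitrary. Constants may depend on $T$ and $T'$. Delete from $\G_{0,n}$ the vertices within $10r$ of $\Pi$. For $0<t<n$, let $E_t$ be the event that the diameter bound holds, that $S(t)$ is visited only once by $S[0,n]$, and that $S(t)$ lies in a remaining component of capacity at least $rK^{0.9}$.

\smallskip\noindent\emph{Step 1: reduction to $E_t$.}
Divide $[0,n]$ into $TK^{2.01}$ intervals of length $m=r^2K^{-0.01}$. With probability tending to one in the stated order of limits, every one of these intervals $I$ has the following properties:
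\begin{itemize}
\item $\diam S(I)\le r$;
\item $\sum_{s,t\in I}G(S(s)-S(t))\le K^{0.005}m^{3/2}$;
\item $I$ contains at least $cm$ times whose positions are visited only once.
\end{itemize}
These follow from Gaussian tail bounds, from \eqref{kac}, and from the ergodic theorem for the two-sided walk, respectively.

Suppose also that $\gamma$ exists. Choose vertices $x_0,\dots,x_q$ on it, with $q=K/20$ and $|x_j-x_0|\in[4jr,4jr+1]$. For each $j\ge1$, choose an interval $I_j$ of the division with $x_j\in S(I_j)$. The sets $S(I_j)$ lie in one remaining component, and $\dist(S(I_i),S(I_j))\ge r|i-j|$. The sum of their normalized occupation measures has mass $q$ and energy at most $Cq(K^{0.01}+\log K)/r$. The component therefore has capacity at least $rK^{0.9}$, and $E_t$ holds for at least $cm$ times $t$. By Markov's inequality, it is enough to prove that $\max_tP(E_t)\le K^{-10}$ for large $K$ and $N$.

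\smallskip\noindent\emph{Step 2: comparison with the free field.}
Take a very large box in $\Z^3$, centred at the origin. Let $\varphi$ be the Gaussian free field on its metric graph, with unit conductances, value $0$ on the boundary of the box, and value $r^{1/2}$ at the origin. We use Lupu's isomorphism \cite{Lu} in the form of \cite[Proposition 2.4]{ALS}. It couples $\varphi$ with a Poisson process of excursions from $0$ to $0$ inside the box, in which a trajectory of $\ell$ steps has intensity $c\,r\,6^{-\ell}$, so that $\varphi>0$ on every edge used by these excursions. Take $\Pi$ independent of this coupling.

For $y\in r\Z^3$, let $Q_y=y+[-2r,2r]^3$. Call $Q_y$ \emph{marked} if $\Pi$ meets $y+[0,r)^3$. The marks are independent and have a common probability $\pi_K\asymp K^{-1/4}$. A marked cube lies within $6r$ of $\Pi$. Let $F$ be the event that the component of $0$ in
$$\{x\in B(0,T'N):\varphi(x)>0,\ x\text{ lies in no marked cube}\}$$
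has capacity at least $rK^{0.9}$.

Translate $S(t)$ to the origin; the translate of $\Pi$ is still independent of the increments of $S$. On $E_t$, we obtain an excursion by following $S[t,n]$, then any trajectory from $S(n)$ to $S(0)$ that avoids $S(t)$, and then $S[0,t]$. For fixed $t$, different choices give different excursions. The weights $6^{-\ell}$ of the connecting trajectories sum to a Green's function of the walk killed at the origin and outside the box. This is at least $c/N$ if the box is large enough. So, given $\Pi$, the excursions obtained in this way have total intensity at least $cK^{-1}P(E_t\mid\Pi)$. Any one of them forces $F$. Hence
\begin{equation}\label{EF}
P(E_t)\le CK\,P(F).
\end{equation}

\smallskip\noindent\emph{Step 3: exchanging marks for a shift.}
Consider the $O(K^3)$ cubes $Q_y$ that meet $B(0,T'N)$ and do not contain $0$. For each, choose a function $f_y\ge0$ of unit Dirichlet energy, linear on edges and supported in $Q_y$, with $f_y\ge cr^{-1/2}$ on $y+[-r,r]^3$.

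We modify the field once for each cube, in a fixed order. Write the current field as $Zf_y+\varphi^\perp$, where $Z$ is standard normal and independent of $\varphi^\perp$. With $\Phi$ the normal distribution function, replace $Z$ by
$$Z'=\begin{cases}\Phi^{-1}\big(\pi_K\Phi(Z)\big)&\text{if $Q_y$ is marked},\\ \Phi^{-1}\big(\pi_K+(1-\pi_K)\Phi(Z)\big)&\text{otherwise}.\end{cases}$$
Then $Z'$ is standard normal and independent of $\varphi^\perp$. So each step preserves the law of the field and its independence of the unused marks. In the unmarked case, $\Phi(Z')-\Phi(Z)=\pi_K(1-\Phi(Z))$, which gives $Z'-Z\ge c\pi_K/(1+Z^+)$.

Except with probability $CK^3\exp(-K^{0.02}/2)$, all the variables $Z$ are at most $K^{0.01}$. The final field $\varphi'$ then satisfies
$$\varphi'(x)\ge\varphi(x)+\lambda\mathbf 1\{|x|>6r\},\qquad\lambda:=cK^{-0.26}r^{-1/2},$$
at all points of $B(0,T'N)$ outside the marked cubes. Let $\mathcal K$ be the component of $0$ in $\{x\in B(0,T'N):\varphi'(x)\ge\lambda\mathbf 1\{|x|>6r\}\}$. Apart from the exceptional event, $F$ implies $\capa(\mathcal K)\ge rK^{0.9}$.

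\smallskip\noindent\emph{Step 4: the capacity of $\mathcal K$.}
Let $\Xi$ be the sum of $\varphi'$ over the inner endpoints of the $V$ edges leading to the boundary of the box. For a compact connected set $A\ni0$ away from these edges, let $e_A$ be its equilibrium measure relative to the box. Its mass $|e_A|$ is at least $\capa(A)$. Given the field on $A$, the variable $\Xi$ is Gaussian with mean $\int\varphi'\,de_A$ and variance $V-|e_A|$. By the strong Markov property of the field \cite{Lu}, this also holds for $A=\mathcal K$.

We have $\int\varphi'\,de_{\mathcal K}\ge\lambda(|e_{\mathcal K}|-Cr)$, since $e_{\mathcal K}(B(0,6r))\le Cr$. Computing $E(e^{\lambda\Xi})$ once with $A=\{0\}$ and once with $A=\mathcal K$ gives
$$E\exp\big(\tfrac12\lambda^2|e_{\mathcal K}|\big)\le\exp\big(6\lambda r^{1/2}+C\lambda^2r\big)\le C.$$
Therefore $P(F)\le CK^3\exp(-K^{0.02}/2)+C\exp(-cK^{0.38})$. With \eqref{EF}, this proves the bound required in Step 1.
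\end{proof}

\subsection{Long paths pass through splitters}

\begin{proposition}\label{block}
For every $\eta>0$ there exist $\varepsilon>0$ and a set $\mathcal R$ of scales with the following properties. For large $k$, at least $k/6$ of the scales up to $L^k$ belong to $\mathcal R$. For $N\in\mathcal R$, with probability at least $1-\eta$, every path in $\G$ that lies in $B(0,4N)$ and has diameter at least $N$ passes through an $(\varepsilon,N)$-splitter.
\end{proposition}

\begin{proof}
\emph{Step 1: shells in which we can resample.}
Let $\eta_1$ be given by Lemma \ref{local} for $A=10^8$. For $z\in2\Z^3$ and a scale $\rho$, let $\Sigma$ be the sphere of radius $2\rho$ about $z$. We use a distance $w$ proportional to $\rho$, an even time $m=\nu\rho^2\le\eta_1\rho^2$, a number $\theta$, and integers $\ell,\ell'$. They will satisfy $\theta\rho\le w\le\rho/1000$ and $(\ell+1)m<\rho^2$.

Block $i$ is the walk during $[im,(i+1)m]$, and its \emph{segment} is $[S(im),S((i+1)m)]$. The block is \emph{selected} if $S(im)$ is within $10w$ of $\Sigma$. We call $(z,\rho)$ \emph{good} if the walk starts outside $U(z,\rho)$ and the following hold.
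\begin{itemize}
\item[(G1)] Every block that comes within $\rho/2$ of $\Sigma$ stays within $w$ of its initial point.
\item[(G2)] If block $i$ is selected, then $|S(jm)-S(im)|\le\rho/10$ for $|j-i|\le\ell+1$, and $|S(jm)-S(im)|>2w$ for $|j-i|>\ell$.
\item[(G3)] At most $\ell'$ blocks are selected, and their segments have lengths in $[\theta\rho,w/2]$. Any two halves of these segments which are not consecutive in time are at distance at least $\theta\rho$.
\end{itemize}
Under (G1) and (G2), each selected block lies in one visit to $U(z,\rho)$, together with its $\ell$ neighbours on either side. It follows that if an extension of $\omega$ is good, then so is $\omega$. Thus not being good is hereditary. In particular, goodness depends only on the visits to $U(z,\rho)$.

The parameters can be chosen so that, for large $\rho$, a walk from $z$ is good with probability at least $1-\eta_1$. To see this, consider Brownian motion, which spends only a bounded range of times in the shell. Almost surely it has no double point on a given sphere, because a sphere has zero capacity for the kernel $|x-y|^{-2}$; see \cite{FS}.

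First choose a time $\tau$ over twice which the displacement is less than $\rho/10$, with high probability. By compactness, we can then choose $w$ so that, with high probability, no two times more than $\tau/2$ apart have positions within $12w$ of $\Sigma$ and within $2w$ of each other. Next take $\nu$ to be a small negative power of $2$, and $\ell=\lfloor\tau/m\rfloor$. Finally choose $\theta$ and $\ell'$, using that finitely many Brownian positions are almost surely in general position. The invariance principle and transience transfer the estimate to the walk.

Let $a$ and $\varepsilon_0$ be given by Lemma \ref{plant} for these $\theta,\nu$. Call a scale $\rho$ \emph{admissible} if $L^{-a}\rho$ is regular. We will fix $K=L^{200\kappa}$ large. Let $\mathcal R$ consist of the sufficiently large scales $N$ for which at least one sixth of the $\kappa+1$ scales in $[K^{0.005}r,K^{0.01}r]$ are admissible. By Lemma \ref{reg}(i) and averaging, $\mathcal R$ has lower density at least $1/5$ among the scales. Let $N\in\mathcal R$.

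\smallskip\noindent\emph{Step 2: candidates.}
Let $\Pi_0$ be independent of $S$ and contain each site independently with probability $K^{-1/5}r^{-3}$. Its points in $B(0,5N)$ are the \emph{candidates}. Link two candidates at distance at most $200K^{0.01}r$. The expected number of connected sets of $21$ candidates is $O(K^{2.8}K^{-20\cdot0.17})=o(1)$. So, with probability tending to one, each cluster has at most $20$ candidates. If this fails, we make no selection below.

Split the admissible scales in $[K^{0.005}r,K^{0.01}r]$ into $1000$ consecutive runs, each with at least $\kappa/7000$ members. To a run with extreme members $\rho_-,\rho_+$, associate the interval $[\rho_-/100,100\rho_+]$. A number lies in at most two of these intervals. Hence each cluster has a run whose interval contains none of its at most $190$ mutual distances. Use the first such run.

On the cluster, being at distance less than $\rho_-/100$ is then an equivalence relation, whose classes we call \emph{groups}. Give each group a centre $z\in2\Z^3$ within distance $2$ of one of its members. The balls $B(z,5\rho_+)$ of different groups are disjoint.

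By Lemma \ref{local}, a group has no good scale in its run with probability at most $K^{-4}$. The expected number of groups is $O(K^3)$. So, with probability tending to one, all groups have a good scale. For each group that has one, use the smallest, together with its sphere $\Sigma$ and its selected blocks.

\smallskip\noindent\emph{Step 3: resampling.}
Suppose that we replace a selected block by another trajectory with the same endpoints, which also stays within $w$ of its initial point. This preserves (G1)--(G3). It does not alter the visits to the smaller shells of the same group or to the shells of other groups. So the whole selection is unchanged. Consequently, given $\Pi_0$, the selection, and the walk outside the selected blocks, these blocks are independent bridges conditioned to stay within $w$ of their initial points. Resample them independently from this law, and call the result $\widetilde S$. Then $\widetilde S$ is a simple random walk independent of $\Pi_0$.

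Call a group \emph{successful} if each of its selected blocks, for the original walk $S$, has the property in Lemma \ref{plant}. By (G3), that property implies the confinement to distance $w$. Given $(\Pi_0,\widetilde S)$, the groups with a good scale are therefore successful independently, each with probability at least $\varepsilon_0^{\ell'}$.

Take $K$ so large that $20K^{-1/20}\le\varepsilon_0^{\ell'}$. We can then construct $\Pi\subset\Pi_0$ with two properties. Given $(\Pi_0,\widetilde S)$, each point of $\Pi_0$ is kept independently with probability $K^{-1/20}$. Among groups with a good scale, only successful ones contain kept points. Thus $(\widetilde S,\Pi)$ has the law considered in Proposition \ref{sparse}.

\smallskip\noindent\emph{Step 4: conclusion.}
Choose $T$ so that $S$ visits $B(0,5N)$ after time $TN^2$ with probability at most $\eta/3$. Suppose that it does not, and that every candidate belongs to a group with a good scale. Put $\varepsilon=\varepsilon_0K^{-2}$. By \eqref{hreg}, an $(\varepsilon_0,\rho)$-splitter with $r\le\rho\le N$ is an $(\varepsilon,N)$-splitter. Let $\gamma$ be a path in the trace of $S$, inside $B(0,4N)$ and of diameter at least $N$, which passes through no $(\varepsilon,N)$-splitter.

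We claim that $\gamma$ does not come within distance $1$ of the sphere $\Sigma$ of a successful group. Otherwise, it has a vertex near $\Sigma$ in some block $i$. By (G1), blocks $i-1,i,i+1$ are selected and lie within $4w$ of $\Sigma$, whereas unselected blocks are more than $9w$ from $\Sigma$. By (G3), the splitters $H_{i-1},H_{i+1}$ of blocks $i\pm1$ are therefore splitters of the whole walk, and the time interval between them is isolated. To travel a distance of order $N$, the path $\gamma$ must pass through one of them. This proves the claim. Hence $\gamma$ stays outside these spheres, and $\dist(\gamma,\Pi)>11r$.

Describe $\gamma$ by a sequence of times $t_0,t_1,\dots$, such that for each $j$ either $|t_{j+1}-t_j|=1$ or $S(t_j)=S(t_{j+1})$. We turn it into a connected set in the trace of $\widetilde S$. Time steps are available for $\widetilde S$ as well. An identity $S(t_j)=S(t_{j+1})$ also holds for $\widetilde S$, unless one of the two times is in a selected block.

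In that case, (G1) and (G2) show that the two times lie in blocks whose indices differ by at most $\ell$. We join $\widetilde S(t_j)$ to $\widetilde S(t_{j+1})$ by the part of $\widetilde S$ between these times. This part stays within $\rho/5$ of the corresponding sphere, and so is more than $11r$ from $\Pi$. The same is true of the resampled blocks that are used.

Each point has moved by at most $2w$. We thus obtain a path in the trace of $\widetilde S[0,2TN^2]$ of diameter at least $N/2$, at distance more than $11r$ from $\Pi$. By Proposition \ref{sparse}, this has probability at most $\eta/3$ when $K$, and then $N$, is large. The exceptional events of Step 2 also have probability at most $\eta/3$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{current}}\label{sec:main}

We first prove a deterministic statement about measures, and then apply it to the energy of the current.

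\subsection{Preliminary lemma}

\begin{lemma}\label{porous}
Let $M\ge1$ and $\varepsilon\in(0,1)$. Let $\mu$ be a finite measure on $\Z^3$, let $\rho_1>\dots>\rho_k\ge L$ be scales, and let $Z_j,\Omega_j\subset\Z^3$. Assume the following two conditions.
\begin{itemize}
\item[(I)] For each $v$ in the support of $\mu$, at least $k/4$ indices $j$ satisfy $\dist(v,Z_j)\le2$.
\item[(II)] For each $j$ and $z\in Z_j$, we have $\mu(B(z,\rho_j))\le M\mu(\Omega_j\cap B(z,5\rho_j))$.
\end{itemize}
Then there exists $c=c(M,\varepsilon)>0$ such that
$$\mu\big\{v:\dist(v,\Omega_j)<\varepsilon\rho_j/2\text{ for at most }ck\text{ indices }j\big\}\le e^{-ck}\mu(\Z^3).$$
\end{lemma}

\begin{proof}
For $\lambda\in(0,1]$, define
$$\psi_j=\Big(1-\frac{4\dist(\cdot,Z_j)}{\rho_j}\Big)^+,\qquad\chi_j=\Big(1-\frac{2\dist(\cdot,\Omega_j)}{\varepsilon\rho_j}\Big)^+,\qquad F_j=\prod_{l\le j}(1+\lambda\psi_l)\Big(1-\frac{\chi_l}2\Big).$$
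On a ball of radius $5\rho_j$, the oscillation of $\log F_{j-1}$ is at most $C\sum_{l<j}\rho_j/(\varepsilon\rho_l)\le C/\varepsilon$.

Take a maximal $\rho_j/4$-separated subset of $Z_j$. The balls of radius $\rho_j$ around its points cover the support of $\psi_j$, and the balls of radius $5\rho_j$ have bounded overlap. So (II) gives
$$\int F_{j-1}\psi_j\,d\mu\le C_1\int F_{j-1}\chi_j\,d\mu,$$
where $C_1=C_1(M,\varepsilon)\ge1$ does not depend on $\lambda$. With $\lambda=1/(2C_1)$, we obtain $\int F_j\,d\mu\le\int F_{j-1}\,d\mu$. Hence $\int F_k\,d\mu\le\mu(\Z^3)$.

By (I), $F_k\ge(1+\lambda/2)^{k/4}2^{-ck}$ on the set in the statement, $\mu$-almost everywhere. This is at least $e^{ck}$ for small $c$.
\end{proof}

\subsection{Checking the conditions (I) and (II)}

\begin{proof}[Proof of Theorem \ref{current}]
Let $k_0$ be the largest integer with $L^{k_0}\le n^\sigma/10$. Take $A'$ large, depending on $\sigma$ and $A$. Let $\eta$ be given by Lemma \ref{local} for $A'$, and let $\varepsilon,\mathcal R$ be given by Proposition \ref{block} for $\eta$. Let $\rho_1>\dots>\rho_k$ be the members of $\mathcal R$ between a large constant and $L^{k_0}$. For large $n$, we have $k\ge k_0/7\ge c\log n$.

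Let $Z_j$ be the set of $z\in2\Z^3$ such that
\begin{itemize}
\item[(a)] every path in $\G$ from $B(z,2\rho_j)$ to the complement of $B(z,3\rho_j)$ passes through an $(\varepsilon,\rho_j)$-splitter;
\item[(b)] $Y(z,\rho_j)\le Th(\rho_j)$, where $T$ is given by Corollary \ref{Y} for $A'$ and $\alpha=1/28$.
\end{itemize}

\smallskip\noindent\emph{Condition (I).}
The failure of (a) is hereditary, with $m=2$. Indeed, a path violating (a) for $\omega$ may be taken in $\{2\rho_j-1\le|x-z|\le3\rho_j+1\}$. It then lies in the trace of any extension $\omega'$. Suppose that it passes through a splitter of $\omega'$. That splitter lies in a single visit, and its terminal edges are crossed only once by $\omega'$. So the visit comes from $\omega$. Discarding the other visits of $\omega'$ preserves (S1)--(S3), so the path passes through a splitter of $\omega$, which is a contradiction.

By Proposition \ref{block}, (a) fails with probability at most $\eta$ for a walk started at $z$. Lemma \ref{local} and Corollary \ref{Y} now show that a given $z\in2\Z^3$ belongs to at least $k/4$ of the sets $Z_j$, except with probability $2e^{-A'k}$. Take a union bound over $z\in B(0,n+2)$. For $A'$ large, with probability at least $1-n^{-A}$, condition (I) holds for every measure on $S[0,n]$. We work on this event, and the rest of the proof is deterministic.

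Fix $x,y$ as in the theorem. Write $R=R_{\G_{0,n}}(x,y)$ and
$$\mu(v)=\tfrac12\sum_{e\ni v}\cur(e)^2,\qquad\text{so that}\qquad\mu(\Z^3)=R.$$
Let $\Gamma$ be the random path representing $\cur$. Let $J(A)$ be the probability that $\Gamma$ visits $A$, and write $J(I)=J(S(I))$ for a time interval $I$.

Call a splitter $H$ \emph{active} if its terminal edges belong to $\G_{0,n}$ and $x,y\notin S(H)$. Any splitter through which $\Gamma$ passes is active. If $I$ is an active splitter or one of its wires, then $J(I)$ is the absolute current in either terminal edge. The current in $\G_I$ is then $J(I)$ times a unit current between the ends of $I$. Let $\Omega_j$ be the union of the cores of the wires of all active $(\varepsilon,\rho_j)$-splitters.

\smallskip\noindent\emph{Condition (II).}
Let $I\subset[0,n]$ be any time interval. Let $\mathcal E(I)$ be the energy of $\cur$ on $\G_I$, and let $\Delta$ be the oscillation of the voltage on $S(I)$. The energy $\mathcal E(I)$ is the mean voltage drop of $\Gamma$ along edges of $\G_I$. Since the voltage decreases along $\Gamma$, we get $\mathcal E(I)\le J(I)\Delta$. Dirichlet's principle in $\G_I$ gives $\Delta^2\le\Lambda(I)\mathcal E(I)$. Therefore
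$$\mathcal E(I)\le J(I)^2\Lambda(I).$$
Let $z\in Z_j$ and $\rho=\rho_j$. Apply this bound to the pieces defining $Y(z,\rho)$, intersected with $[0,n]$. Each of the boundedly many edges meeting $B(z,\rho_*)$ carries current at most $J(B(z,2\rho))$. By (b),
\begin{equation}\label{up}
\mu(B(z,\rho))\le C\,J\big(B(z,2\rho)\big)^2h(\rho).
\end{equation}

Let $J_*$ be the largest value of $J(W)$ over wires $W$ of active $(\varepsilon,\rho)$-splitters contained in $B(z,4\rho)$, with $J_*=0$ if there are none. Suppose that $\Gamma$ visits $B(z,2\rho)$. Since $|x-y|>6\rho$, it also leaves $B(z,3\rho)$. By (a), it then visits the core of one of these wires.

Cover $B(z,4\rho)$ by $C\varepsilon^{-3}$ sets of diameter less than $\varepsilon\rho$. If one of these sets meets the core of a wire $W$, then all its trace points belong to $S(W)$. It is therefore visited by $\Gamma$ with probability at most $J_*$. It follows that $J(B(z,2\rho))\le C\varepsilon^{-3}J_*$. On the other hand, (S3) gives
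$$\mu\big(\Omega_j\cap B(z,5\rho)\big)\ge\varepsilon h(\rho)J_*^2.$$
With \eqref{up}, this proves (II), with $M$ independent of $n,x,y$.

\smallskip\noindent\emph{Decay of the current.}
We claim that each wire $W$ of an active $(\varepsilon,\rho)$-splitter $H$ satisfies
\begin{equation}\label{split}
J(W)\le(1-\varepsilon^2/6)J(H).
\end{equation}
Let $a,b$ be the outer endpoints of the terminal edges of $W$. By (S3), the resistance $R'$ between them through $W$ is at least $\varepsilon h(\rho)$. By (S1) and (S2), the resistance $R''$ between them in the rest of $\G_H$ is at most $5\Lambda(H)\le5h(\rho)/\varepsilon$. The voltage difference between $a$ and $b$ is at most $J(H)R_{\G_H}(a,b)=J(H)R'R''/(R'+R'')$. Dividing by $R'$ gives \eqref{split}.

Let $v\in S[0,n]$ lie outside the exceptional set of Lemma \ref{porous}. Among the more than $ck$ corresponding scales, choose $c'k$ whose successive ratios are at least $1/\varepsilon$. At each of these scales $\rho$, the vertex $v$ is within $\varepsilon\rho/2$ of the core of a wire $W$ of an active splitter. In particular, $v\in S(W)$.

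The splitter $H'$ at the next smaller chosen scale contains $v$ and has diameter at most $\varepsilon\rho/100$. So its terminal edges lie within distance less than $\varepsilon\rho$ of the core of $W$, and hence belong to $\G_W$. Thus $J(H')\le J(W)$. Iterating \eqref{split}, every edge at $v$ has current at most $(1-\varepsilon^2/6)^{c'k}$.

Since $k\ge c\log n$, we can choose $\delta>0$ so that this bound is less than $n^{-\delta}$, and so that $e^{-ck}\le n^{-3\delta}$. Both endpoints of any edge with $|\cur(e)|\ge n^{-\delta}$ then belong to the exceptional set. Lemma \ref{porous} gives \eqref{current1}.

Finally, $R$ is the voltage drop along a geodesic from $x$ to $y$. By \eqref{current1}, at most $n^{-\delta}R$ edges have current at least $n^{-\delta}$, and no edge has current more than one. Hence
$$R\le n^{-\delta}d_{\G_{0,n}}(x,y)+n^{-\delta}R,$$
which gives the last assertion.
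\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{current} with $\sigma=1/10$, $A=2$, $x=0$ and $y=S(n)$. We have $P(|S(n)|<n^{1/10})\le Cn^{-6/5}$. Each cut time $k<n$ gives a different edge with unit current. So, except with probability $Cn^{-6/5}$,
$$\C_n\le1+n^{-3\delta}R_n\qquad\text{and}\qquad R_n\le2n^{-\delta}D_n.$$
All three quantities are at most $n+1$, and $E(R_n)\ge cn^{1/2}$. This gives \eqref{main1}, after decreasing $\delta$ if necessary.

For the almost sure statement, use the Borel--Cantelli lemma. The additive term $1$ is harmless. Indeed, if $\C_n\ge2$, then $\C_n\le2n^{-3\delta}R_n$. If $\C_n=1$, we need a polynomial lower bound on $R_n$ on the same event. Since $R_n\ge|S(n)|^2/n$ is not enough for this, we use the current. By \eqref{split} and the proof above, with high probability the path $\Gamma$ passes through a splitter near the origin at one of the $k/4$ scales given by (I) for $v=0$. The largest of these scales, say $\rho$, is at least $L^{k/4-1}\ge n^c$. With $z$ the corresponding point of $Z_j$, we have $J(B(z,2\rho))=1$. The proof of (II) then gives $R_n\ge c\,h(\rho)\ge n^{c'}$. Decreasing $\delta$ once more completes the proof.
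\end{proof}

\section{Proof of Theorem \ref{plane}}\label{sec:plane}

In this section $d=2$. The idea is that groups of three parallel resistors, placed in series along the trace, make at each scale a contribution comparable to that of the cut times. The contributions of different scales add up.

\subsection{Non-intersection estimates}

We use two known estimates, with the value of the exponent from \cite{LSW}. First, two independent walks started at distance at most $x\ge1$ from each other satisfy
\begin{equation}\label{ni}
P\big(S^1[0,t]\cap S^2[0,t]=\emptyset\big)\le C(x^2/t)^{5/8}.
\end{equation}
The same bound holds when they are stopped on leaving a ball of radius $\sqrt t$ about one of the starting points. See \cite{LaCut}.

Second, let two independent Brownian motions start within $1/10$ of $(-1,0)$ and $(1,0)$, and stop them on leaving $B(0,K)$, where $K\ge10$. With probability at least $cK^{-5/4}$, the following event occurs:
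\begin{itemize}
\item the two trajectories are disjoint;
\item in $B(0,2)$, they stay in $\{x_1<-1/2\}$ and $\{x_1>1/2\}$, respectively;
\item outside $B(0,K/2)$, they stay in $\{x_1<-K/4\}$ and $\{x_1>K/4\}$, respectively.
\end{itemize}
This is the non-intersection estimate with separation at both ends; see \cite{LaBM,LSWsharp}.

By the invariance principle, the second estimate holds for walks with all distances multiplied by $u$, once $u\ge u_0(K)$. The constant $c$ does not depend on $K$. We may also require that both durations be at most $CK^2u^2$. Indeed, by \eqref{ni} and the strong Markov property, the expected duration restricted to the event is at most $Cu^2\sum_{2^j\le K}4^j2^{-5j/4}\le Cu^2K^{3/4}$.

\subsection{A recursive inequality}

A trajectory of duration $\rho^2$ from the origin is a \emph{$(\rho,\beta)$-resistor} if
\begin{itemize}
\item it stays in $[-\rho,5\rho]\times[-\rho,\rho]$ and ends in $\{x_1\ge3\rho\}$;
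\item the resistance in its trace between $\{x_1\le\rho\}$ and $\{x_1\ge2\rho\}$ is at least $\beta$.
\end{itemize}
We use the same name for translates and for reflections in a vertical line. For large $\rho$, the first condition has probability at least some $p_1>0$, and it implies the second with $\beta=\rho^{-2}$. For $p_0\le p_1$, let $\beta(\rho)>0$ be the largest $\beta$ such that $S[0,\rho^2]$ is a $(\rho,\beta)$-resistor with probability at least $p_0$.

\begin{proposition}\label{rec}
For a suitable $p_0$, there exist $c>0$ and $j_0$ such that, for each $j_1\ge j_0$ and all sufficiently large scales $N$,
$$\beta(N)\ge c\sum_{j=j_0}^{j_1}L^{3j/4}\beta(L^{-j}N).$$
\end{proposition}

\begin{proof}
\emph{Step 1: triples.}
For a large scale $s$, consider a trajectory of duration $16s^2$, translated to start at $(-20s,0)$. Divide its time into consecutive intervals $P_0,W_1,P_1,W_2,P_2,W_3,P_3$ of durations $3s^2,s^2,3s^2,s^2,3s^2,s^2,4s^2$. Call it a \emph{triple} if the following hold.
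\begin{itemize}
\item It stays in $B(0,40s)$ and ends within $2s$ of $(20s,0)$.
\item During $W_1,W_2,W_3$ it forms $(s,\beta(s))$-resistors, the second one reflected. They start within $s/10$ of $(-3s/2,4s)$, $(3s/2,0)$ and $(-3s/2,-4s)$, respectively.
\item During $P_0$ and $P_2$ it stays in $\{x_1<-s\}$, and during $P_1$ and $P_3$ it stays in $\{x_1>s\}$.
\item The parts $P_0$ and $P_2$ intersect, and so do $P_1$ and $P_3$, at times at least $s^2$ away from all the $W_i$.
\end{itemize}
In the plane, intersections can be forced by steering along crossing curves. So the probability $p(s)$ of a triple is at least $cp_0^3$.

The three resistors are disjoint. Define a function on the trace of a triple as follows. It is $0$ on $P_0\cup P_2$ and $1$ on $P_1\cup P_3$. On each resistor, it is the equilibrium potential between the two half-planes of that resistor, equal to $0$ on the left and $1$ on the right. These definitions agree, and the Dirichlet energy is at most $3/\beta(s)$.

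\smallskip\noindent\emph{Step 2: triples in series.}
Let $s=L^{-j}N$, and divide $[N^2/3,2N^2/3]$ into intervals of length $16s^2$. For such an interval $I$, its \emph{past} and \emph{future} are the parts of $S[0,N^2]$ before and after $I$. Call $I$ \emph{useful} if the following hold.
\begin{itemize}
\item The walk during $I$ is a triple, and it lies in $\{N<x_1<2N\}$.
\item The past and future are disjoint. In the coordinates of the triple, their points in $B(0,40s)$ lie in $\{x_1<-10s\}$ and $\{x_1>10s\}$, respectively.
\item The past lies in $\{x_1<2N\}$ and the future lies in $\{x_1>N\}$.
\item The trajectory $S[0,N^2]$ satisfies the first condition for a resistor with $\rho=N$.
\end{itemize}
For a useful $I$, extend the function of Step 1 by $0$ on the past and $1$ on the future, and call it $f_I$. It equals $0$ on $\{x_1\le N\}$ and $1$ on $\{x_1\ge2N\}$. Its gradient is supported on edges that are crossed only during the three resistors of $I$.

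These supports are disjoint for different useful intervals, over all $j$. At equal scales this is clear. If $I'$ has a smaller scale than $I$, then its duration is less than $s^2$. A common edge would make $I'$ meet one of the resistor intervals of $I$. One of the two intersections in the triple $I$ would then join the past of $I'$ to its future, which is impossible.

Let $Z_j$ be the number of useful intervals at scale $L^{-j}N$, and put
$$Z=\tfrac13\sum_{j=j_0}^{j_1}\beta(L^{-j}N)Z_j.$$
Apply Dirichlet's principle to the sum of the functions $f_I$, weighted by the corresponding $\beta(s)$. It shows that, if $Z>0$, then $S[0,N^2]$ is an $(N,Z)$-resistor.

\smallskip\noindent\emph{Step 3: moments.}
Write $p=p(s)$ and $K=L^j$. Condition on the triple in $I$. Apply the separated estimate to the reversed past and the future, with $u=20s$ and outer radius $c_1N$. Here $c_1$ is small enough that the durations are at most $N^2/4$. Then steer the past to end about $3N/2$ to the left of the triple, and the future to end about $2N$ to its right. This makes $I$ useful, so
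$$E(Z_j)\ge cpK^2K^{-5/4}=cpK^{3/4}.$$
Here $j$ exceeds an absolute constant, and $N$ is large depending on $j$. Likewise, \eqref{ni} gives $E(Z_j)\le CpK^{3/4}$.

Next let $I,I'$ be two intervals at scale $s$ whose indices differ by $q\ge1$, and let $2t$ be the time between them. Condition on the triples in $I$ and $I'$. If both intervals are useful, then the $t$ steps before and after $I$ are disjoint, and the same holds for $I'$. These two events are independent, and each has probability at most $Cq^{-5/8}$ by \eqref{ni}.

The parts of the walk before and after all these steps must also be disjoint. If they start at distance $\Delta$, this has conditional probability at most
$$C\Big(\frac{1+\Delta^2}{N^2}\Big)^{5/8}\le C\Big(\frac{qs^2}{N^2}\Big)^{5/8}\Big(1+\frac{\Delta^2}{qs^2}\Big).$$
To control $\Delta$, split each stretch of $t$ steps at the times $2^{-i}t$, measured from the adjacent triple. The increment over $[2^{-i-1}t,2^{-i}t]$ is independent of non-intersection up to time $2^{-i-1}t$. By the Cauchy--Schwarz inequality and \eqref{ni}, the expected squared displacement of the stretch, restricted to its non-intersection event, is at most
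$$C\sum_{i\ge0}(i+1)^2\,2^{-i}t\,(2^i/q)^{5/8}\le Cqs^2q^{-5/8}.$$
Thus both intervals are useful with probability at most $Cp^2q^{-5/8}K^{-5/4}$. Summing over pairs gives
$$E(Z_j^2)\le CpK^{3/4}+Cp^2K^{3/2}.$$

Choose $j_0$, depending on $p_0$, so that $pK^{3/4}\ge1$ for $j\ge j_0$. Then $\|Z_j\|_2\le CE(Z_j)$, and hence $\|Z\|_2\le CE(Z)$. The constant $C$ does not depend on $p_0,j_0,j_1$. The Paley--Zygmund inequality gives $P(Z\ge E(Z)/2)\ge p_2$ for an absolute constant $p_2>0$. Taking $p_0=p_1\wedge p_2$, we conclude that $\beta(N)\ge E(Z)/2$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Fix $j_1$ with $c(j_1-j_0+1)\ge2$. For large scales $N$, Proposition \ref{rec} shows that $u(N)=N^{-3/4}\beta(N)$ satisfies
$$u(N)\ge2\min_{j_0\le j\le j_1}u(L^{-j}N).$$
By iteration, $\beta(N)\ge cN^{3/4+2\delta}$ for some $\delta>0$.

Given a large $n$, take the scale $N$ with $N^2\le n<L^2N^2$. With probability bounded below, $S[0,N^2]$ is an $(N,\beta(N))$-resistor and $S[N^2,n]$ stays in $\{x_1\ge2N\}$. On this event $R_n\ge\beta(N)$. Hence $E(R_n)\ge cn^{3/8+\delta}$. The comparison with $E(\C_n)$ follows from \eqref{cut}.
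\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AG} M.~Aizenman and G.~Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \emph{J. Stat. Phys.} 63 (1991).
\bibitem{ARC} L.~de Arcangelis, S.~Redner and A.~Coniglio, Anomalous voltage distribution of random resistor networks and a new model for the backbone at the percolation threshold, \emph{Phys. Rev. B} 31 (1985).
\bibitem{ALS} J.~Aru, T.~Lupu and A.~Sep\'ulveda, The first passage sets of the 2D Gaussian free field: convergence and isomorphisms, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BH} J.~B\"aumler and T.~Hutchcroft, On self-similar random quotients of the line, arXiv:2610.39953.
\bibitem{BS} D.~Beliaev and S.~Smirnov, On dimension of porous measures, \emph{Math. Ann.} 323 (2002).
\bibitem{BL} K.~Burdzy and G.~F.~Lawler, Rigorous exponent inequalities for random walks, \emph{J. Phys. A} 23 (1990).
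\bibitem{BLP} K.~Burdzy, G.~F.~Lawler and T.~Polaski, On the critical exponent for random walk intersections, \emph{J. Stat. Phys.} 56 (1989).
\bibitem{Cr} D.~A.~Croydon, Random walk on the range of random walk, \emph{J. Stat. Phys.} 136 (2009).
\bibitem{DW} J.~Ding and M.~Wirth, Percolation for level-sets of Gaussian free fields on metric graphs, \emph{Ann. Probab.} 48 (2020).
\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez, Cluster capacity functionals and isomorphism theorems for Gaussian free fields, \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin, Existence of phase transition for percolation using the Gaussian free field, \emph{Duke Math. J.} 169 (2020).
\bibitem{FS} P.~J.~Fitzsimmons and T.~S.~Salisbury, Capacity and energy for multiparameter Markov processes, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).
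\bibitem{KR} P.~Koskela and S.~Rohde, Hausdorff dimension and mean porosity, \emph{Math. Ann.} 309 (1997).
\bibitem{La92} G.~F.~Lawler, Escape probabilities for slowly recurrent sets, \emph{Probab. Theory Related Fields} 94 (1992).
\bibitem{LaBM} G.~F.~Lawler, Hausdorff dimension of cut points for Brownian motion, \emph{Electron. J. Probab.} 1 (1996), no.~2.
\bibitem{LaCut} G.~F.~Lawler, Cut times for simple random walk, \emph{Electron. J. Probab.} 1 (1996), no.~13.
\bibitem{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner, Values of Brownian intersection exponents II: plane exponents, \emph{Acta Math.} 187 (2001).
\bibitem{LSWsharp} G.~F.~Lawler, O.~Schramm and W.~Werner, Sharp estimates for Brownian non-intersection probabilities, in \emph{In and Out of Equilibrium}, Progr. Probab. 51, Birkh\"auser, 2002.
\bibitem{Lu} T.~Lupu, From loop clusters and random interlacements to the free field, \emph{Ann. Probab.} 44 (2016).
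\bibitem{LW} T.~Lupu and W.~Werner, The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph, \emph{Probab. Theory Related Fields} 171 (2018).
\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.
\bibitem{SLD} Q.~Shi, X.~Li and Y.~Deng, Fractal dimensions of paths on three-dimensional random-walk traces, arXiv:2610.39612.
\bibitem{Sh12} D.~Shiraishi, Exact value of the resistance exponent for four dimensional random walk trace, \emph{Probab. Theory Related Fields} 153 (2012).
\bibitem{Sh26} D.~Shiraishi, Graph distance and percolation dimension of three-dimensional Brownian motion, arXiv:2610.32137.
\bibitem{SW} D.~Shiraishi and S.~Watanabe, Graph distance and effective resistance of the four-dimensional random walk trace, arXiv:2602.17076.
\end{thebibliography}

\end{document}
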